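\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sR}{\mathsf R}
\newcommand{\sk}{\mathsf k}
\newcommand{\eps}{\varepsilon}
\newcommand{\inc}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\dist}{\operatorname{dist}}

\title[Heat conduction in interacting Lorentz tubes]
{Finite heat conductivity in Lorentz tubes with interacting particles}
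\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a periodic Lorentz tube whose particles exchange energy at small discs, each of which carries one bound particle. The bulk dynamics is deterministic, reversible and piecewise symplectic, and no parameter is rescaled. We prove that at every density and temperature the Green--Kubo coefficients of mass and heat transport exist and are finite. For a tube of length $L$ between two thermostats, we show that the linear response current is of order $1/L$. The proof has two ingredients. First, a polynomially small noise does not change the statistics of the gas for a polynomially long time. Second, the billiard amplifies this noise so much that it damps every observable which is odd in the velocities. Together they make the Green--Kubo integral almost monotone in its time horizon.
\end{abstract}

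\maketitle

\section{Introduction}

According to Fourier's law, a sample of length $L$ placed between two thermostats carries a heat current of order $1/L$. Deriving this from deterministic mechanics is an old problem, see \cite{BLR00}. For the periodic Lorentz gas it is solved in the whole space \cite{BSC91} and, by Dolgopyat and N\'andori \cite{DN16}, in a tube with thermostated ends (see also \cite{NT21}). However, as stressed in \cite{DN16}, Lorentz particles do not interact. Each keeps its energy forever, so heat conduction is only a by-product of mass diffusion. One would like to know what happens when the particles exchange energy.

The rigorous results on this question are of three kinds.

(i) A noise is added in the bulk \cite{Be08, BO11, BHLLO15}.

(ii) The system is driven by a chaotic dynamics which plays the role of the noise \cite{BK13, CLO23}.

(iii) The dynamics is mechanical, but one passes to a limit of weak coupling, rare collisions or low density \cite{DL11, BGNST17, BP26, DHM24}. For billiard lattices this program was proposed in \cite{GG08}.

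For mechanical models with fixed parameters, such as the Lorentz gas with rotating discs \cite{MLL01, EY06}, the evidence for normal transport is numerical or heuristic. We know of no published proof that the Green--Kubo integral of such a model converges in the thermodynamic limit. The present paper gives one.

Our model is a symplectic relative of the rotating disc model. In every cell of an arbitrary finite horizon Lorentz tube we place a small disc with one particle circling on its rim. A particle which hits the rim with tangential speed above a threshold $v_0$ is captured, and it knocks the bound particle out, as in Newton's cradle. The radius is small but fixed. The threshold is any positive number. We prove that for every density and temperature the Green--Kubo matrix exists and is finite and positive definite (Theorem \ref{thm:GK}). We also prove that the conductance of the thermostated tube lies between $c/L$ and $C/L$ (Theorem \ref{thm:tube}).

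Let us say what is not proved. The results concern linear response. We do not derive the heat equation, and we do not show that the two definitions of conductivity give the same constant. Our argument uses the particular collision rule and does not cover colliding hard discs. Finally, the new statements are the existence of the limits and the upper bounds. The lower bounds are supplied by the particles which are too slow to be captured, and they follow from the classical theory.

Here is the idea. To study times of order $T$, we add a noise of size $T^{-A}$. The system has a monotone quadratic form, as semi-dispersing billiards do \cite{LW95}. We deduce that the noise does not affect correlations up to time $T^2$ (Proposition \ref{prop:stab}). On the other hand, a particle which avoids the discs for a time $C\log T$ amplifies the noise to order one. If the discs are small, such particles have density $T^{-\gamma}$ with a small $\gamma$. We use them as tools to reverse the velocity of any other particle. It follows that odd observables relax in a time much shorter than $T$ (Proposition \ref{prop:odd}). By time reversal, only the odd part of the resolvent can make the Green--Kubo integral grow. So doubling $T$ increases it by a summable relative amount at most. We never need hyperbolicity or mixing of the interacting system.

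Several ideas are borrowed. The splitting of the resolvent by parity was used for chains with velocity flips in \cite{Be08, BO11}. Rare mobile objects which make other moves possible are a standard device for kinetically constrained lattice gases \cite{BT04}. Section \ref{ScLocal} is in the spirit of the detectability lemma \cite{AALV09}. Section \ref{ScClear} is a quantitative Hopf argument on a Katok horseshoe \cite{Ka80}.

Section \ref{ScPrel} defines the model and collects the facts about billiards that we use. Section \ref{ScRes} states the two theorems and the propositions behind them. Section \ref{ScThm} derives the theorems from Propositions \ref{prop:stab} and \ref{prop:odd}. The former is proved in Section \ref{ScStab} and the latter in Sections \ref{ScLocal}--\ref{ScFlip}. Appendix \ref{AppHorse} constructs the horseshoe, and Appendix \ref{AppAux} contains two short auxiliary arguments.

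\section{Preliminaries}
\label{ScPrel}

\subsection{Notation}
The letters $C,c$ stand for positive constants which may depend on the parameters of the model, but not on the length of the tube or on the time scale. An \emph{absolute} constant depends on nothing. We write $a\asymp b$ if $ca\le b\le Ca$.

\subsection{Sinai billiard}
Let $\cD$ be the cylinder $\mathbb R\times(\mathbb R/\mathbb Z)$ from which a $\mathbb Z$-periodic family of disjoint closed convex scatterers is removed. Their boundaries are $C^3$ with positive curvature, and the horizon is finite. The $m$th \emph{cell} is the part where $m\le q_1<m+1$. Let $\cF:\cM\to\cM$ be the collision map of the tube. By \emph{area} on $\cM$, or on any other cross-section, we mean the invariant flux measure. Let $\cF_0$ be the quotient of $\cF$ by translations, with the normalized area. Our general reference is \cite{CM06}. We use the following facts.

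\smallskip
(B1) $\cF$ is uniformly hyperbolic. Take a quadrilateral of stable and unstable manifolds of $\cF$, and go around it along the strong stable and unstable manifolds of the unit speed flow. One returns to the initial orbit with a time shift equal to the signed area of the quadrilateral \cite[Section 6.11]{CM06}.

(B2) $\cF$ is conservative and ergodic \cite{SzV04}. Hence, for any unstable curve $W$ and stable curve $W'$ in $\cM$, some forward iterate of $W$ crosses $W'$. Indeed, a forward iterate of $W$ and a backward iterate of $W'$ fully cross Cantor rectangles of positive area \cite[Chapter 7]{CM06}, and arbitrarily long orbits lead from the first rectangle to the second.

(B3) If $0\le\varphi\le1$ is Lipschitz, then by \cite[Theorem 7.41]{CM06}
\[
\int\prod_{i=0}^{k-1}\varphi\circ\cF_0^{in}\le\Big(\int\varphi\Big)^k+Ck(1+\operatorname{Lip}\varphi)e^{-cn}.
\]

(B4) Smooth functions of position and velocity have integrable correlations under the flow \cite{Ch07}. The displacement obeys the central limit theorem with positive variance \cite{BSC91}. The points of $\cM$ in the zeroth cell which travel a distance $L$ to the right before colliding in a negative cell have area $O(1/L)$, see \cite[Section 11]{DSzV08} and \cite[Section 3.1]{DN16}.

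\smallskip
Fix a point $o$ in the interior of the zeroth cell of $\cD$ and put $o_m=o+(m,0)$. The next lemma is proved in Appendix \ref{AppHorse}.

\begin{lemma}
\label{lem:horse}
For every $\eta>0$ there are a small parallelogram $\cQ\subset\cM$ in the zeroth cell, a Cantor family $\cX$ of local stable manifolds crossing $\cQ$, and a Cantor family $\cY$ of local unstable manifolds crossing $\cQ$, such that the following holds.
\begin{itemize}
\item[(a)] The forward orbits of the leaves of $\cX$ and the backward orbits of the leaves of $\cY$ stay in a bounded part of the tube. They keep a positive distance from tangencies and from the points $o_m$.
\item[(b)] The holonomies along both families are bi-Lipschitz. The families carry probability measures $\mu_\cX,\mu_\cY$ which give mass $\asymp\delta^d$ to the ball of small radius $\delta$ about any leaf, where $1-\eta<d\le1$.
\item[(c)] Every unstable curve contains an arc which is carried by an iterate of $\cF$, without tangencies and without meeting the points $o_m$, onto a curve crossing a leaf of $\cX$. The same is true for any translate of $\cX$ and for the time reversal of $\cY$.
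\end{itemize}
\end{lemma}

\subsection{The interacting gas}
\label{SSModel}
Let $\Delta_m$ be the disc with center $o_m$ and small radius $r<1/10$, and let $\cD_r=\cD\setminus\bigcup_m\Delta_m$. With $n(a)=(\cos a,\sin a)$ and $u>0$, the incoming and outgoing states on the rim are
\begin{align*}
\inc(a,u,w)&=\big(o_m+rn(a),\,-u\,n(a)+w\,n'(a)\big),\\
\out(a,u,w)&=\big(o_m+rn(a),\,u\,n(a)+w\,n'(a)\big).
\end{align*}
A \emph{loaded} disc carries one bound particle, its \emph{bead}. The bead has a state $(\theta,w)$ with $|w|>v_0$ and moves along the rim by $\dot\theta=w/r$. All other particles are \emph{free}, and all masses equal one. Free particles follow the billiard flow in $\cD_r$, with one exception. If a particle arrives at a loaded disc with tangential velocity $w'$ and $|w'|>v_0$, there is an \emph{exchange}:
\begin{equation}
\label{eq:rule}
\big(\inc(a,u,w'),\ (\theta,w)\big)\longmapsto\big(\out(\theta,u,w),\ (a,w')\big).
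\end{equation}
Thus the projectile stays where it lands, and its normal speed goes to the old bead, which leaves. In polar coordinates, \eqref{eq:rule} reverses the radial momentum and swaps two canonical pairs. It preserves the energy, the symplectic form and the flux measure, and it is reversible.

Particles of speed at most $v_0$ never take part in an exchange, and faster ones stay faster than $v_0$. So the gas consists of an ideal \emph{slow} component and an interacting \emph{fast} component, which evolve separately.

\subsection{Thermostats and currents}
\label{SSCurrent}
The tube of length $L$ is $\cD_r\cap\{0<q_1<L\}$. The discs with $m_0\le m<L-m_0$ are loaded, where $m_0$ is a constant and $L>2m_0$. A particle reaching an end disappears. Particles enter at both ends according to Poisson processes with intensity $\zeta|v_1|e^{-\beta|v|^2/2}\,dt\,dq_2\,dv$. This defines a Markov process $X_t$. It has an invariant measure $\mu$ under which the free particles are Poisson with intensity $\nu=\zeta e^{-\beta|v|^2/2}dq\,dv$, and the beads are independent with density proportional to $e^{-\beta w^2/2}$ on $|w|>v_0$. The process is always started from $\mu$.

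It is convenient to let the particles fly freely in separate \emph{leads} before they enter and after they leave. The evolution of the tube together with the leads is then deterministic, invertible and measure preserving.

Choose a smooth function $\chi$ such that $\chi(q)-q_1$ is periodic and vanishes near $q_1\in\mathbb Z$, and $\chi$ is constant on each disc. For $\alpha=(\alpha_0,\alpha_1)$ give every particle the charge $\alpha(v)=\alpha_0+\alpha_1|v|^2/2$. The total current is the sum over the free particles
\[
J=\sum_i\alpha(v_i)\,v_i\cdot\nabla\chi(q_i).
\]
Exchanges do not contribute because $\chi$ is constant on the discs. Put
\begin{equation}
\label{eq:kappa}
\kappa_L(\lambda)=\frac1L\int_0^\infty e^{-\lambda t}\,\E[J(X_0)J(X_t)]\,dt.
\end{equation}
This is a nonnegative quadratic form in $\alpha$. It is the sum $\kappa^s_L+\kappa^f_L$ of the slow and fast contributions.

Formula \eqref{eq:kappa} also gives the response to the thermostats. Multiply the intensity at the left end by $e^{\delta\alpha(v)}$, which changes its activity and temperature. Start from the local equilibrium that interpolates linearly between the two ends. Then $\kappa_L(\lambda)/L$ is the Abel mean in time of $\partial_\delta\E[J(X_t)/L]$ at $\delta=0$. This is checked in Appendix \ref{AppAux}.

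\section{Results}
\label{ScRes}

\subsection{Transport coefficients}
For every $\cD$ and $o$ there exist $r_0>0$ and $m_0$ such that the following theorems hold for all $0<r<r_0$ and all $\zeta,\beta,v_0>0$.

\begin{theorem}
\label{thm:GK}
The Green--Kubo limit
\[
\kappa=\lim_{\lambda\to0}\ \lim_{L\to\infty}\kappa_L(\lambda)
\]
exists, and $0<\kappa<\infty$ for every $\alpha\ne0$.
\end{theorem}

In particular the heat conductivity at zero particle current, which is $\beta^2\min_{\alpha_0}\kappa(\alpha_0,1)$, is finite and positive.

\begin{theorem}
\label{thm:tube}
For every $L>2m_0$ the conductance $G_L=\lim_{\lambda\to0}\kappa_L(\lambda)/L$ exists, and
\[
\frac{c|\alpha|^2}{L}\le G_L\le\frac{C|\alpha|^2}{L}.
\]
The fast contributions satisfy $\limsup_{L\to\infty}LG_L^f\le\kappa^f$.
\end{theorem}

From now on $|\alpha|=1$ and, after a change of the time unit, $\beta=1$. Both theorems come from one inequality.

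\begin{proposition}
\label{prop:mono}
If $\lambda$ is small, $\lambda/2\le\lambda'\le\lambda$ and $2m_0<L\le\lambda^{-4}$, then
\[
1+\kappa_L^f(\lambda')\le(1+C\sqrt\lambda)\,\big(1+\kappa_L^f(\lambda)\big).
\]
\end{proposition}

\subsection{A small auxiliary noise}
\label{SSNoise}
Except in Section \ref{SSSlow}, we now keep only the fast component. To \emph{truncate at speed $\bar v$} means to delete the free particles faster than $\bar v$, and to replace an exchange by a specular reflection whenever $u^2+w^2>\bar v^2$. The truncated dynamics is reversible and preserves the restricted measure, still denoted by $\mu$. In time $t$ an influence travels at most $2\bar vt+2$ cells.

Let $T$ be large and $2m_0<L\le T^4$. Truncate at speed $\log T$, and put $\eps=T^{-A}$. Describe a free particle by its speed and by $(q_1,q_2,\vartheta/2\pi)$, where $\vartheta$ is its direction. Divide the latter space into cubes of side $1/(2\lceil T^{100}\rceil)$, and keep those lying over $\cD_r$.

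Each cell has a Poisson clock of rate $p\le1$. When it rings, every cube of the cell is selected independently with probability $1/\log T$, and a vector $\sigma$ is drawn uniformly from $[-\eps,\eps]^3$. The particles in the selected cubes are translated by $\sigma$, each cube being treated as a torus. Speeds do not change.

For given rings the noisy evolution, with the leads, is invertible and measure preserving. Let $P_t=e^{t\cL}$ be the semigroup of the noisy process on $L^2(\mu)$, and let $\Theta$ reverse all velocities, including those of the beads. Then $P_t^*=\Theta P_t\Theta$.

\begin{proposition}
\label{prop:stab}
There is an absolute constant $A\ge300$ such that for $t\le T^2$ the correlation $\langle J,P_tJ\rangle$ differs from its value without noise by at most $T^{-10}$.
\end{proposition}

\begin{proposition}
\label{prop:odd}
One can choose $p$ and $1\le t_*\le T^{1/20}$ so that for every $\psi$ with $\|\psi\|_\infty\le T^7$ the function $g=P_{t_*/2}^*P_{t_*}\psi$ satisfies
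\[
\|g-\Theta g\|^2\le T^{1/4}\big(\|\psi\|^2-\|P_{t_*}\psi\|^2\big)+1.
\]
\end{proposition}

\section{Proof of Theorems \ref{thm:GK} and \ref{thm:tube}}
\label{ScThm}

\subsection{Thermodynamic limit}
Let $C_L(t)=L^{-1}\E[J(X_0)J(X_t)]$, without truncation or noise. Clearly $|C_L(t)|\le C$.

\begin{lemma}
\label{lem:limit}
Truncation at speed $\bar v$ changes $C_L(t)$ by at most $C(1+t)e^{-\bar v^2/13}$. The limit $\kappa^f(\lambda)=\lim_L\kappa_L^f(\lambda)$ exists, and for $\lambda\le1$
\begin{equation}
\label{eq:limit}
|\kappa_L^f(\lambda)-\kappa^f(\lambda)|\le C\lambda^{-3}L^{-1}\log^2L.
\end{equation}
\end{lemma}

\begin{proof}
Write $J=\sum_mj_m$, where $j_m$ is the contribution of the $m$th cell. At time zero these are independent and centered. Let $Y^{\bar v}_m$ be the value of $j_m$ at time $t$ for the truncated process. It depends only on the data within $2\bar vt+2$ cells of $m$. It equals $j_m(X_t)$ unless the true process has a free particle faster than $\bar v$ in this region before time $t$. Such a particle is present initially, or enters the region, or leaves a rim. By stationarity this has probability at most $C(1+t)^2e^{-\bar v^2/3}$. Fourth moments are bounded, so
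\[
\big|\E[(Y_m^{\bar v+1}-Y_m^{\bar v})J(X_0)]\big|\le C(1+t)\,\bar v^{1/2}e^{-\bar v^2/12}.
\]
Summing over $\bar v,\bar v+1,\dots$ gives the first claim.

For all but $C\bar v(1+t)$ values of $m$, the number $\E[Y_m^{\bar v}J(X_0)]$ depends on neither $m$ nor $L$. By the above it converges as $\bar v\to\infty$. For the remaining $m$ it is $O(\sqrt{\bar v(1+t)})$. Taking $\bar v=\log L$, we see that $C_L(t)$ is within $C(1+t)^2L^{-1}\log^2L$ of a limit. This gives \eqref{eq:limit}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:mono}}
Take $T=1/\lambda$ and $\tilde J=J\mathbf 1_{|J|\le T^5}$. For $s\in[\lambda/2,\lambda]$ put
\[
\psi=(s-\cL)^{-1}\tilde J,\qquad \sk(s)=\langle\tilde J,\psi\rangle .
\]
By Lemma \ref{lem:limit} and Proposition \ref{prop:stab},
\begin{equation}
\label{eq:close}
|\sk(s)-L\kappa_L^f(s)|\le T^{-5}.
\end{equation}
Since $\Theta\tilde J=-\tilde J$, we have $(s-\cL^*)^{-1}\tilde J=-\Theta\psi$. Therefore
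\begin{equation}
\label{eq:der}
\sk'(s)=\langle\Theta\psi,\psi\rangle=\|\psi\|^2-\tfrac12\|\psi-\Theta\psi\|^2\ge-\tfrac12\|\psi-\Theta\psi\|^2 .
\end{equation}

We have $\|\psi\|_\infty\le T^7$ and $\|\cL\psi\|^2\le4\|\tilde J\|^2\le CL$. The Dynkin martingale of $\psi$ has variance $2t\langle\psi,-\cL\psi\rangle\le2t\,\sk(s)$ at time $t$, see \cite[Chapter 2]{KLO12}. Hence, for the noisy process,
\[
V:=\|\psi\|^2-\|P_{t_*}\psi\|^2=\E\operatorname{Var}\big(\psi(X_{t_*})\mid X_0\big)\le Ct_*^2\,(\sk(s)+L).
\]
Let $\psi_1=P_{t_*/2}\psi$ and $S=P^*_{t_*/2}P_{t_*/2}$, so that $g=S\psi_1$. Then $\|\psi-\psi_1\|^2\le Ct_*^2L$. Since $0\le S\le1$, also $\|\psi_1-g\|^2\le\langle\psi_1,(1-S)\psi_1\rangle\le V$. Proposition \ref{prop:odd} now gives
\[
\|\psi-\Theta\psi\|^2\le T^{1/2}(\sk(s)+L).
\]
By \eqref{eq:der}, the logarithmic derivative of $\sk+L$ is at least $-T^{1/2}$. Integrate from $\lambda'$ to $\lambda$ and use \eqref{eq:close}. \qed

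\subsection{The fast component}
Take $L=\lfloor\lambda^{-4}\rfloor$. By \eqref{eq:limit}, Proposition \ref{prop:mono} holds with $\kappa^f$ in place of $\kappa^f_L$. Iterating it along $\lambda,\lambda/2,\dots$, we get
\[
1+\kappa^f(\lambda')\le e^{C\sqrt\lambda}\big(1+\kappa^f(\lambda)\big)\quad\text{for all }\lambda'\le\lambda .
\]
So the upper limit of $\kappa^f$ at zero is finite and does not exceed the lower limit.

For fixed $L$ the same iteration applies to $\kappa_L^f$ once $\lambda\le L^{-1/4}$ is small. Thus $G_L^f$ exists and is finite. For large $L$ we may start at $\lambda=L^{-1/4}$. Then \eqref{eq:limit} gives $LG_L^f\le\kappa^f+o(1)$.

\subsection{The slow component}
\label{SSSlow}
This is an ideal Lorentz gas in $\cD_r$. Let $\mathsf D(\lambda)$ be the Laplace transform of the autocorrelation of $v\cdot\nabla\chi$ at unit speed. By (B4) it is bounded and has a positive limit at zero. Rescaling the speed gives
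\[
\lim_{L\to\infty}\kappa^s_L(\lambda)=c\int_{|v|\le v_0}\alpha(v)^2\,|v|\,\mathsf D(\lambda/|v|)\,e^{-|v|^2/2}dv .
\]
As $\lambda\to0$ this tends to a positive definite form. Theorem \ref{thm:GK} follows.

Almost every trajectory leaves the finite tube in both time directions. So the response of the ideal gas converges to its stationary value, which is
\[
G_L^s=c\,\mathsf t_L\int_{|v|\le v_0}\alpha(v)^2\,|v|\,e^{-|v|^2/2}dv .
\]
Here $\mathsf t_L$ is the flux of unit speed trajectories which cross the tube from left to right. To each crossing assign its first collision in the leftmost cell where it has one. Then (B4) gives $\mathsf t_L\le C/L$.

Conversely, with probability bounded below a trajectory in the infinite tube advances by $3L$ in time $L^2$. It then crosses at least $L$ of the intervals $[m,m+L]$. By periodicity $L^2\mathsf t_L\ge cL$. Theorem \ref{thm:tube} follows.

\section{Proof of Proposition \ref{prop:stab}}
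\label{ScStab}

In this section $\Gamma$ denotes various powers of $T$ whose exponents are absolute and independent of $A$.

\subsection{Regular orbits}
Keep the particles which are in the tube or will enter it before time $2T^2$. Condition on their number, which we may assume to be at most $T^5$. Label them, letting an ejected particle inherit the label of the projectile. A phase point is now $x=(q,v)$, where a bead has the coordinate $r\theta$. Its density is proportional to $e^{-|v|^2/2}$.

Condition also on the rings. Outside an event of probability $T^{-100}$, either there are no rings and nothing to prove, or we can choose times $0=t_0<\dots<t_M=t$ which include all ring times and have steps between $\Gamma^{-1}$ and $T^{-200}$.

An \emph{event} is a collision, an entry or an exit. Call $x_0$ \emph{regular} if its noiseless orbit has at most one event in each step, has no bead faster than $\log T$, and keeps a margin $\Gamma^{-1}$ from each of the following:
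\begin{itemize}
\item the boundary of the phase space at time zero, and events at the times $t_j$;
\item tangencies, and the corners at the ends of the tube;
\item the two thresholds in the collision rule;
\item the faces of the cubes at ring times.
\end{itemize}
By stationarity, two events in a step of length $h$ have probability $O((T^4h\log T)^2)$. A violation of a margin $\delta$ has probability at most $\Gamma\sqrt\delta$. So we can choose the margin to make irregular points have probability at most $T^{-100}$.

Let $x_0,\dots,x_M$ be a regular orbit at the times $t_j$. On the $\Gamma^{-1}$-ball about $x_j$, the noiseless step $\Phi_j$ has $C^2$ norm at most $\Gamma$. The noisy step $\tilde\Phi_j$ is $\Gamma\eps$-close to it in $C^1$ there.

\subsection{The linearized problem}
For a tangent vector $\xi=(\xi_q,\xi_v)$ put $Q(\xi)=\xi_q\cdot\xi_v$. Between events $Q$ grows at the rate $|\xi_v|^2$. Entries and exits do not affect $\xi$. A specular reflection preserves $|\xi_q|$ and does not decrease $Q$.

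The same is true of an exchange. In this paragraph a dot denotes the variation of a quantity in \eqref{eq:rule}, of the collision time $s$, or of the energy $E$ of the pair. Both before and after the exchange, the pair contributes
\[
(r\dot a-w'\dot s)^2+(r\dot\theta-w\dot s)^2+u^2\dot s^2
\]
to $|\xi_q|^2$. Its contributions to $Q$ are
\begin{align*}
Q^-&=r\dot a\,(\dot w'-u\dot a)+r\dot\theta\,\dot w-\dot s\dot E,\\
Q^+&=r\dot\theta\,(\dot w+u\dot\theta)+r\dot a\,\dot w'-\dot s\dot E .
\end{align*}
So $Q^+-Q^-=ru(\dot a^2+\dot\theta^2)\ge0$.

Each step begins and ends with a free flight lasting at least $\Gamma^{-1}$. Hence $\xi'=D\Phi_j\xi$ satisfies
\begin{equation}
\label{eq:Q}
Q(\xi')-Q(\xi)\ge\Gamma^{-1}(|\xi_v|^2+|\xi'_v|^2),\qquad|\xi_q'|\le|\xi_q|+|\xi_v|+|\xi'_v| .
\end{equation}
Near the regular orbit consider the map between spaces of equal dimension
\[
\cH(y_0,\dots,y_M)=\big(q(y_0),\ y_1-\Phi_0y_0,\ \dots,\ y_M-\Phi_{M-1}y_{M-1},\ q(y_M)\big).
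\]
We claim that on the orbit
\begin{equation}
\label{eq:inverse}
\|(D\cH)^{-1}\|\le\Gamma .
\end{equation}
Let $\boldsymbol\xi=(\xi_0,\dots,\xi_M)$ and $b=|D\cH\boldsymbol\xi|$. Sum the first inequality in \eqref{eq:Q} over $j$. The sum telescopes up to errors, and the position components of $\xi_0$ and $\xi_M$ are at most $b$. So all velocity components have squares at most $\Gamma b(|\boldsymbol\xi|+b)$. The second inequality gives the same bound for the position components. Thus $|\boldsymbol\xi|^2\le\Gamma b(|\boldsymbol\xi|+b)$, which proves \eqref{eq:inverse}.

\subsection{Shadowing}
Define $\tilde\cH$ like $\cH$, with the noisy steps. Let $A$ be large. By \eqref{eq:inverse} and the inverse function theorem, both maps are injective on a $\Gamma^{-1}$-ball about the regular orbit. Moreover, within distance $\Gamma\eps$ of this orbit there is a noisy orbit with the same initial and final positions. Call its initial point $\Psi(x_0)$. The map $\Psi$ is injective: two regular orbits with the same image are $\Gamma\eps$-close and have the same value of $\cH$.

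Block elimination shows that $|\det D\cH|$ is the Jacobian of the map which sends the initial point of a noiseless orbit to its initial and final positions. The same holds for $\tilde\cH$ and noisy orbits. Therefore
\[
|\det D\Psi|=|\det D\cH|\,/\,|\det D\tilde\cH|=1+O(\Gamma\eps),
\]
by \eqref{eq:inverse} and because the dimension is at most $\Gamma$. The Gaussian density also changes by a factor $1+O(\Gamma\eps)$.

Choose $A$ so that all these errors are below $T^{-100}$. Then $\Psi$ couples the two processes so that, with probability $1-O(T^{-100})$, their values of $J(X_0)J(X_t)$ differ by at most $T^{-100}$. The exceptional event is handled by the Cauchy--Schwarz inequality, since $\|J\|_{L^4}^2\le CT^4$. \qed

\section{Localization}
\label{ScLocal}

We begin the proof of Proposition \ref{prop:odd}. In this section we reduce it to a statement about trajectories which feel no noise near a given cell.

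\subsection{Conventions}
Let $\eta>0$ be a small absolute constant, to be chosen at the end. The letter $K$ denotes various quantities $T^{C\eta}$, where $C$ is absolute and independent of $\eta$. Since $T$ is large, $K$ absorbs constants and powers of $\log T$. Put
\[
\eps_*=\eps^3,\qquad t_*=\eps_*^{-2\eta},\qquad R=\lceil T^{C_0\eta}\rceil,\qquad p=\frac1{Rt_*},\qquad\tau=T^{-1/100}.
\]
The absolute constant $C_0$ is fixed in Lemma \ref{lem:quiet}, and $R\ge t_*^2$. An event of probability $O(T^{-100})$ is \emph{negligible}. All functions that we compare are bounded by $O(T^7)$.

Fix a cell $m$. Let $B$ and $B^*$ consist of the cells within distance $3R$ and $5R$ of it. Put $f=P_{t_*}\psi$. Let $U$ be the conditional expectation of $\psi(X_{t_*})$ given $X_0$, the rings in $B^*$, and the injections at those ends of the tube which belong to $B^*$. Define
\[
\cE=\cE_m=\E|U-f(X_0)|^2+T^{-10}.
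\]
The last term absorbs the contributions of negligible events.

Given $X_0$, the rings and injections in disjoint sets of cells are independent. The corresponding variables $U-f(X_0)$ are then mutually orthogonal projections of $\psi(X_{t_*})-f(X_0)$. Hence
\begin{equation}
\label{eq:sumE}
\sum_m\cE_m\le11R\big(\|\psi\|^2-\|P_{t_*}\psi\|^2\big)+T^{-6}.
\end{equation}

\subsection{Merging two realizations}
We discard the realizations in which some clock rings more than $T$ times before $t_*$. They have probability at most $T^4/T!$. For the others an influence travels fewer than $R/4$ cells in time $t_*$, in either time direction.

\begin{lemma}
\label{lem:merge}
Suppose that two realizations have the same rings outside $B$. Suppose also that at some time in $[0,t_*]$ their states, leads included, differ only in $B$, and that they have the same $X_{t_*}$. Then their values of $U$ differ by at most $e^{-T}$.
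\end{lemma}

\begin{proof}
Their data agree at distances above $4R$ from $m$. Resample the rings and injections outside $B^*$, in the same way for both. Within distance $9R/2$ of $m$ the states at time $t_*$ do not change. Further away they depend only on common data. So the two states remain equal, unless the new rings are among those discarded. Now average over the resampling.
\end{proof}

Let $\Prob^0$ be the law conditioned on having no rings in $B$ during $[0,t_*]$, an event of probability at least $e^{-7}$. Its realizations $\omega$ will be called \emph{trajectories}. We write $f(\omega)=f(X_0)$. A trajectory is determined by its rings and by its state $\omega_s$, leads included, at any one time $s$. This state has the equilibrium law and is independent of the rings. To modify a trajectory at time $s$ means to modify $\omega_s$, keep the rings, and run the dynamics in both directions.

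\begin{lemma}
\label{lem:rho}
There is a function $0\le\rho\le2T^7$ with $\E^0\rho^2\le K\cE$ such that
\begin{equation}
\label{eq:rho}
|f(\omega)-f(\omega')|\le\rho(\omega)+\rho(\omega')
\end{equation}
for trajectories with the same rings in each of the following cases.
\begin{itemize}
\item[(a)] On a subinterval of $[0,t_*]$ of length $2\log^{-2}T$ they differ in only one free particle. This particle is in $B$, at distance at least $1/\log T$ from the boundary of the tube. Its two states have the same speed and are $\eps$-close.
\item[(b)] $\omega'$ is obtained by adding a particle which is just leaving the tube through an end in $B$, at a time in $[0,t_*)$.
\end{itemize}
\end{lemma}

\begin{proof}
Call a time bad if a cell of $B$ has more than $\log T$ particles, or a particle in $B$ shares its cube with another, or one is within $2\eps$ of a face. Divide $[0,t_*]$ into intervals of length $\log^{-2}T$. By stationarity and Markov's inequality, it is negligible that bad times fill half of one of them. On this event, and on the discarded one, put $\rho=2T^7$.

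Otherwise, in case (a), let $y,y'$ be the two states of the particle at a time which is not bad. Add a ring at this time which selects its cube and no other occupied cube. Use the shift $\sigma$ for $\omega$ and $\sigma+y-y'$ for $\omega'$. Both shifts are allowed for at least $1/8$ of all $\sigma$. After the ring the two realizations coincide, so Lemma \ref{lem:merge} applies. The probability that the only ring in $B$ is of this kind is at least $cp\log^{-3}T$. Averaging over such rings gives \eqref{eq:rho} with
\[
\rho^2=Cp^{-1}\log^3T\ \big(\E_B|U-f(X_0)|^2+e^{-T}\big),
\]
where $\E_B$ integrates over the rings in $B$ only. We may cut $\rho$ off at $2T^7$. In case (b), Lemma \ref{lem:merge} applies with no ring added.
\end{proof}

\subsection{Reduction to single velocities}
Let $F_i$ reverse the velocity of the particle $i$, free or bound. On trajectories it acts at time $t_*/2$. In the next two sections we prove that
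\begin{equation}
\label{eq:goal}
\E^0\sum_{i\text{ in cell }m}|f(\omega)-f(F_i\omega)|^2\le K\tau^{-5}\cE .
\end{equation}
Let us see that this suffices.

Take a realization of the unconditioned process. Keep its state at time $t_*/2$ and erase the earlier rings in $B$. This does not change $X_{t_*}$, and the new realization has density at most $e^7$. By Lemma \ref{lem:merge}, $f(X_0)$ changes by at most $C\cE$ in mean square. Erasing the later rings in $B$ does not change $X_0$.

Now $g(X_{t_*/2})=\E[f(X_0)\mid X_{t_*/2}]$. By Jensen's inequality, \eqref{eq:goal} therefore implies
\[
\int\sum_{i\text{ in cell }m}|g-g\circ F_i|^2d\mu\le K\tau^{-5}\cE_m .
\]
Given the positions and the velocities up to sign, the signs are independent and uniform. The Walsh expansion in these signs gives $\|g-\Theta g\|^2\le\int\sum_i|g-g\circ F_i|^2d\mu$. Sum over $m$ and use \eqref{eq:sumE}. Proposition \ref{prop:odd} follows if $\eta$ is so small that all the quantities $K$ in the proof, including $t_*$ and $11R$, are at most $T^{1/20}$.

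\subsection{Passages}
A \emph{passage} $z$ is a time $s\in[0,t_*]$ together with a state of one particle on the boundary of the tube in $B$. The boundary includes the scatterers, the rims and the ends. Write $v(z)$ for the speed. Let $dz$ be the flux measure of $\nu$, that is, $\zeta v^2e^{-v^2/2}dv\,ds$ times area.

Let $\omega\oplus z$ be the trajectory obtained by adding this particle to $\omega_s$. On a rim, an incoming particle is added just before its collision and an outgoing one just after. The trajectory $\omega\oplus z$ does not change if $z$ is moved along a piece of orbit with no exchange.

Mecke's formula for the Poisson process gives, for $\varphi\ge0$,
\begin{equation}
\label{eq:Mecke}
\E^0\int\varphi(\omega\oplus z,z)\,dz=\E^0\sum_{z\text{ passage of }\omega}\varphi(\omega,z).
\end{equation}
A particle has a bounded number of passages in time $1/\log T$. So the number of terms on the right is at most $K$, up to a superpolynomially small tail. In particular,
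\begin{equation}
\label{eq:trace}
\E^0\int\rho(\omega\oplus z)^2dz\le K\cE .
\end{equation}

\section{Particles which avoid the discs}
\label{ScClear}

We show that if a particle is close to the horseshoe, then $f$ essentially depends on it only through its speed.

\subsection{Choice of $m_0$ and $r_0$}
Apply Lemma \ref{lem:horse}. Let $\cQ_l$ be the translate of $\cQ$ to the cell $l$, and let $\check\cQ_l$ be its time reversal. We call these \emph{rectangles}. Each has its two families of leaves. Using Lemma \ref{lem:horse}(c), we choose finitely many bundles of orbit segments which avoid tangencies and do not pass through the points $o_l$.

\emph{Links.} Choose an open subset of $\cQ_0$ which is carried into $\cQ_1$ so that an unstable leaf lands across a stable leaf. Do the same with $\check\cQ_0$ in place of $\cQ_1$.

\emph{Fans.} The rays issuing from $o_0$ form unstable curves. Cover the circle of directions by finitely many arcs of length $\eta/3$, and apply Lemma \ref{lem:horse}(c) to each. Describe an oriented line near $o_0$ by its direction $\vartheta$ and its signed distance $b$ from $o_0$. Pulling back leaves of $\cX$, we get \emph{fan leaves} $\vartheta=\gamma_x(b)$. They are defined and uniformly Lipschitz on a fixed interval about $b=0$, and their holonomy is bi-Lipschitz. Every arc of length $\eta$ contains the points $\gamma_x(0)$ of at least $c\eps_*^{-d}$ fan leaves which are $3\eps_*$-separated for all $b$.

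Choose $m_0$ so that these orbits, and those of Lemma \ref{lem:horse}(a), stay in the cells $|l|<m_0$.

\emph{Exit.} Choose an open set $\cO\subset\cQ_0$ which meets an unstable leaf, and whose orbits visit both cells $\pm(m_0+1)$ within a bounded length. This takes two applications of Lemma \ref{lem:horse}(c).

Finally choose $r_0$ so small that all these orbits keep a positive distance from the discs, except for the disc where a fan starts. We also require that each $\gamma_x$ be defined on $[-r_0,r_0]$ and vary there by less than $\eta/10$. These choices depend only on $\cD$ and $o$.

\subsection{Clear passages}
Let $\Delta_l$ be a loaded disc with $|l-m|\le2R$. A passage at a time in $[t_*/10,9t_*/10]$ is \emph{clear} if it is of one of the following kinds:
\begin{itemize}
\item it is in $\cQ_l$ or $\check\cQ_l$, within $\eps_*$ of a leaf;
\item it leaves $\Delta_l$ along a line with $|\vartheta-\gamma_x(b)|\le\eps_*$ for a translated fan leaf;
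\item it arrives at $\Delta_l$, and its time reversal is of the previous kind.
\end{itemize}
Let $\cS$ be the set of clear passages. Let $h(\omega,v)$ be the mean of $f(\omega\oplus z)$ over the clear passages of speed $v$, and put
\[
e(\omega,z)=|f(\omega\oplus z)-h(\omega,v(z))| .
\]

\begin{lemma}
\label{lem:clear}
$\displaystyle\E^0\int_\cS e(\omega,z)^2dz\le K\cE$.
\end{lemma}

\begin{proof}
Fix $\omega$ and $v$, and abbreviate $f(\omega\oplus z)$ and $\rho(\omega\oplus z)$ to $f(z)$ and $\rho(z)$. Let $\cI$ be the integral of $\rho^2$ over all passages of speed $v$, with respect to time and area. By \eqref{eq:trace} it is enough to find a constant $h$ such that the integral of $|f-h|^2$ over the clear ones is at most $K\cI$. All times below lie in $[t_*/20,19t_*/20]$.

\emph{Step 1: asymptotic passages.} Let $z_1,z_2$ be passages on leaves. Suppose that after a bounded time their orbits are on the same stable leaf of a rectangle, and that they are timed so as to approach each other. We claim that
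\begin{equation}
\label{eq:Hopf}
|f(z_1')-f(z_2')|\le\rho(z_1')+\rho(z_2')\quad\text{if }\dist(z_i',z_i)\le3\eps_* .
\end{equation}
Follow the leaf until its length first drops below $c\eps$. This takes $O(\log T)$ collisions. By area preservation and bounded distortion, the expansion up to then is at most $C/\eps$. Since $\eps_*=\eps^3$, the orbit of $z_i'$ stays $o(\eps)$-close to that of $z_i$. It meets no disc, so it does not disturb the other particles. In the middle of the next flight Lemma \ref{lem:rho}(a) applies. The same argument works backward in time for unstable leaves.

\emph{Step 2: time shifts.} Fix a rectangle. For a stable leaf $x$ and an unstable leaf $y$, let $\bar f(s,x,y)$ and $\bar\rho(s,x,y)$ be the means over the $\eps_*$-ball about $(s,x\cap y)$. By Lemma \ref{lem:horse}(b),
\[
\int\bar\rho^2\,ds\,d\mu_\cX\,d\mu_\cY\le C\eps_*^{2d-2}\cI\le K\cI .
\]
By Markov's inequality we can choose $x_0,y_0,y_1$ with $\dist(y_0,y_1)\ge c$ such that this bound persists when $x$ is frozen at $x_0$, or $y$ at $y_0$ or $y_1$, or both.

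Put $H(s)=\bar f(s,x_0,y_0)$. By (B1), going around the quadrilateral with sides $x_0,x,y_0,y_1$ shifts time by $a(x)/v$, where $a(x)$ is its signed area. Apply \eqref{eq:Hopf} four times. For a set of $x$ of measure at least $1/2$ we obtain
\begin{equation}
\label{eq:shift}
\int|H(s+s')-H(s)|^2ds\le K\cI
\end{equation}
whenever $|s'\pm a(x)/v|\le\eps_*$. This set contains $c\eps_*^{-d}$ leaves which are $\eps_*$-separated, and $a$ is bi-Lipschitz. So \eqref{eq:shift} holds for a bounded symmetric set of shifts $s'$ of measure at least $1/K$.

By Lemma \ref{lem:sum} in Appendix \ref{AppAux}, every $s'\in[-1,1]$ is a sum of $K$ such shifts with bounded partial sums. Hence \eqref{eq:shift} holds for all $|s'|\le1$, on a slightly shorter time interval. Since $t_*\le K$, there is a constant $h$ with $\int|H-h|^2ds\le K\cI$, the integral being over $[t_*/15,14t_*/15]$.

\emph{Step 3: one rectangle and its fans.} Let $z$ be a clear passage near a stable leaf or a fan leaf. Pick $x$ according to $\mu_\cX$ among the leaves within $2\eps_*$ of $z$. Use \eqref{eq:Hopf} to go from $z$ to $x\cap y_0$ and then to $x_0\cap y_0$. The leaves available for a given $z$ have measure at least $c\eps_*$, and the $2\eps_*$-neighborhood of a leaf has area at most $C\eps_*$. So the time and leaf of the intermediate point have bounded density with respect to $ds\,d\mu_\cX$. The integral of $|f-h|^2$ over these passages is therefore at most $K\cI$. Unstable leaves are treated symmetrically. The incoming clear passages belong in this way to $\check\cQ_l$.

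\emph{Step 4: different rectangles.} In a link, the passages which are clear at both ends have area at least $c\eps_*^{2-2d}\ge1/K$. The two ends define the same trajectory. So the constants of linked rectangles satisfy $|h-h'|^2\le K\cI$. Any two of our rectangles are joined by at most $5R$ links, and $R\le K$.
\end{proof}

Let $\cO_*$ be the set of points of $\cO$ within $\eps_*$ of an unstable leaf. Its area is at least $c\eps_*^\eta$.

\begin{lemma}
\label{lem:exit}
If the first or the last loaded disc is within distance $2R$ of $m$, then
\[
\E^0\int|h(\omega,v)-f(\omega)|^2v^2e^{-v^2/2}dv\le K\cE .
\]
\end{lemma}

\begin{proof}
Let $z$ be a clear passage in the copy of $\cO_*$ in the cell of that disc. The particle leaves the tube without touching a disc. By Lemma \ref{lem:rho}(b),
\[
|h(\omega,v(z))-f(\omega)|\le e(\omega,z)+\rho(\omega\oplus z)+\rho(\omega).
\]
Square and integrate over such $z$.
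\end{proof}

\section{Reversing one velocity}
\label{ScFlip}

Fix a loaded disc $\Delta_l$ with $|l-m|\le R$. A \emph{hit} is an incoming passage at this disc with tangential speed above $v_0$. Outside a negligible event, all speeds in $B$ during $[0,t_*]$ are at most $\sqrt{300\log T}$. Every hit then produces an exchange.

\subsection{An undisturbed bead}
Let $W\subset[t_*/5,4t_*/5]$ be an interval of length $\tau$, and let $\cW$ be the event that there is no hit during $W$. On $\cW$ let $\Pi_Wf$ be the average of $f$ over the position of the bead and the sign of its velocity, at any time in $W$.

\begin{lemma}
\label{lem:quiet}
$\E^0\mathbf 1_\cW|f-\Pi_Wf|^2\le K\tau^{-4}\cE$.
\end{lemma}

\begin{proof}
Let $(\theta(s),w)$, $s\in W$, be the motion of the bead, with $w^2\le300\log T$. Let $\sR_s$ reverse its velocity at time $s$. This is a measure preserving involution of $\cW$. We produce $\sR_s$ by two exchanges with an auxiliary particle.

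\emph{Step 1: two exchanges.} Take $s_1<s_2$ in $W$, and put $s=(s_1+s_2)/2$ and $u_0=\max(v_0,\sqrt\eta\,|w|)$. For parameters
\[
u_0\le u\le2u_0,\qquad u<w_1<2u,\qquad\theta_1\in\mathbb R/2\pi\mathbb Z
\]
put $\theta_2=\theta_1+w_1(s_2-s_1)/r$, and consider the passages
\begin{align*}
z_1&=\big(s_1,\inc(\theta_1,u,w_1)\big),& z_2&=\big(s_1,\out(\theta(s_1),u,w)\big),\\
z_3&=\big(s_2,\inc(\theta(s_1),u,-w)\big),& z_4&=\big(s_2,\out(\theta_2,u,w_1)\big).
\end{align*}
Let $\omega'$ be $\omega$ with the bead replaced by $(\theta_1,w_1)$ at time $s_1$. By \eqref{eq:rule},
\[
\omega\oplus z_1=\omega'\oplus z_2,\qquad\omega'\oplus z_3=\sR_s\omega\oplus z_4 .
\]
The passages $z_2,z_3$ have equal speeds, and $z_1,z_4$ have the speed $v=\sqrt{u^2+w_1^2}$. Therefore
\begin{multline}
\label{eq:four}
|h(\omega,v)-h(\sR_s\omega,v)|\\
\le e(\omega,z_1)+e(\omega',z_2)+e(\omega',z_3)+e(\sR_s\omega,z_4).
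\end{multline}

\emph{Step 2: making the passages clear.} We claim that all four are clear for a set of parameters of measure at least $1/K$. The line of $\out(a,u,w)$ has $\vartheta=a+\phi$ and $b=r\sin\phi$, where $\phi=\arctan(w/u)$.

The state of $z_3$ is the reversal of that of $z_2$, so they impose a single condition. Since $1\le|w|/u_0\le\eta^{-1/2}$, the angle $\phi$ sweeps an interval of length at least $\sqrt\eta/4>3\eta$ as $u$ varies. By the intermediate value theorem, the equation
\[
\theta(s_1)+\phi=\gamma_x(r\sin\phi)
\]
has a solution $u$ for $c\eps_*^{-d}$ separated leaves $x$.

Now fix $u$ and put $\phi_1=\arctan(w_1/u)$. The passages $z_1,z_4$ lie on the leaves $x,x'$ if
\[
\theta_1-\phi_1=\gamma_x(-r\sin\phi_1),\qquad\theta_2+\phi_1=\gamma_{x'}(r\sin\phi_1).
\]
The first equation determines $\theta_1$. The second then reads $2\phi_1=\gamma_{x'}(0)-\gamma_x(0)+O(\eta)$, with a continuous error, because $\theta_2-\theta_1=o(1)$. The range of $2\phi_1$ is $(\pi/2,2\arctan2)$. So there is a solution for all $x$ and $x'$ in two suitable arcs of length $\eta$.

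All the functions involved have bounded Lipschitz constants. Each solution thus has a $c\eps_*$-neighborhood of parameters giving clear passages, and separated leaves give disjoint neighborhoods. The total measure is at least $c\eps_*^{3-3d}\ge1/K$, as claimed.

Let $\mathcal V$ be the set of speeds $v$ for which the successful pairs $(\theta_1,w_1)$ have measure at least $1/K$. By Fubini's theorem $|\mathcal V|\ge1/K$. The set $\mathcal V$ depends only on the bead and on $s_1,s_2$. On it $v^2\le20u_0^2$, so that $e^{-v^2/2}\ge1/K$. None of these bounds involves $R$ or $p$.

Give the parameters the measure $dz_1\,ds_2$. The exchange, the map $\sR_s$ and the shear $\theta_1\mapsto\theta_2$ preserve measure. So each of the four pairs on the right of \eqref{eq:four} has a distribution bounded by $\Prob^0\times dz$. Lemma \ref{lem:clear} gives
\begin{equation}
\label{eq:hR}
\iint ds_1ds_2\ \E^0\mathbf 1_\cW\int_{\mathcal V}|h(\omega,v)-h(\sR_s\omega,v)|^2dv\le K\cE .
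\end{equation}

\emph{Step 3: finding the auxiliary particle.} We show that
\begin{equation}
\label{eq:fR}
\iint ds_1ds_2\ \E^0\mathbf 1_\cW|f(\omega)-f(\sR_s\omega)|^2\le K\cE .
\end{equation}
If the last loaded disc is within distance $R$ of $l$, this follows from \eqref{eq:hR} and Lemma \ref{lem:exit}.

Otherwise look at the state at the beginning of $W$. Call a free particle \emph{spare} if its speed is in $\mathcal V$ and, within time $\log^{-2}T$, it will make a clear passage through one of $\cQ_{l+2},\dots,\cQ_{l+R}$. Given the bead, the number of spare particles is Poisson with mean at least $R/K$, where $K$ does not involve $R$. Fix $C_0$ so that this mean exceeds $\log^2T$. Then the absence of spare particles is negligible.

Adding a spare particle does not affect $\cW$ and commutes with $\sR_s$. By Mecke's formula, the expectation in \eqref{eq:fR} is bounded, up to a negligible term, by
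\[
\E^0\mathbf 1_\cW\int_{\text{spare}}|f(\omega\oplus z)-f(\sR_s\omega\oplus z)|^2dz .
\]
Lemma \ref{lem:clear} replaces the two values of $f$ by values of $h$, and \eqref{eq:hR} then gives \eqref{eq:fR}.

\emph{Step 4: rotations.} Let $s,s'$ be independent and uniform in the middle half of $W$. By \eqref{eq:fR}, applying $\sR_s$ changes $f$ by at most $K\tau^{-2}\cE$ in mean square on $\cW$. The same then holds for $\sR_{s'}\sR_s$, which rotates the bead by the angle $2w(s-s')/r$. All nontrivial Fourier coefficients of this random angle lie in $[0,1-c\tau^2]$. So averaging over the position of the bead changes $f$ by at most $K\tau^{-4}\cE$ in mean square. One more use of $\sR_s$ takes care of the sign.
\end{proof}

\subsection{Hits in quick succession}
The hits divide $[0,t_*]$ into \emph{gaps}. For a gap $G$ define $\Pi_G$ like $\Pi_W$. A gap has \emph{rank} $0$ if its length is at least $2\tau$. A shorter gap has rank $j+1$ if the next one has rank $j$.

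Put $j_0=20000$. A gap of rank above $j_0$ forces $j_0$ different particles to be within $C\tau\log T$ of the rim at a time in $\tau\mathbb Z$. This has probability at most $Ct_*\tau^{-1}(C\tau\log T)^{j_0}$, which is negligible.

The times of the hits within $O(\tau)$ of a time $s$ depend only on the free particles which are close to the rim at time $s$. Indeed, a particle needs time $c/\log T$ to travel between two obstacles. So these times are not affected by changing the bead at time $s$, or by adding a particle at a scatterer.

\begin{lemma}
\label{lem:burst}
Let $I_j=[t_*/2,\ 3t_*/4+j_0-j]$ and put
\[
a_j=\E^0\sum_G|f-\Pi_Gf|^2,\qquad b_j=\E^0\int e(\omega,z)^2dz .
\]
The sum is over the gaps of rank at most $j$ which meet $I_j$. The integral is over the hits $z$ at times in $I_j$ which open a gap of rank at most $j$ in $\omega\oplus z$. Then $a_j+b_j\le K\tau^{-5}\cE$ for $j\le j_0$.
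\end{lemma}

\begin{proof}
A gap of rank $0$ which meets $I_0$ contains an interval $[i\tau,(i+1)\tau]$ close to $I_0$. Summing Lemma \ref{lem:quiet} over $i$ gives $a_0\le K\tau^{-5}\cE$. Since $j_0$ is absolute, it remains to prove
\[
b_j\le K(a_j+\cE),\qquad a_{j+1}\le K(a_j+b_j+\cE).
\]

Let the hit $z=(s,\inc(a,u,w))$ open the gap $G$ in $\omega\oplus z$. Change the position of the bead and the sign of its velocity during $G$. By \eqref{eq:rule}, the result is $\omega\oplus z'$, with the same $\omega$ and with $z'=(s,\inc(a',u,\pm w))$. The two trajectories have the same $\Pi_Gf$, and their gaps have the same rank. Hence
\[
e(\omega,z)\le|f-\Pi_Gf|(\omega\oplus z)+|f-\Pi_Gf|(\omega\oplus z')+e(\omega,z').
\]
Varying $a'$ rotates the line of $z'$ about the center of the disc. So $z'$ is clear for a fraction at least $1/K$ of the angles $a'$. Average over these angles, and use \eqref{eq:Mecke} and Lemma \ref{lem:clear}. This proves the first inequality.

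Now take a gap $G$ of rank $j+1$ which meets $I_{j+1}$. It ends with a hit $z$ at a time $s\in I_j$, and $z$ opens a gap of rank $j$. Write the trajectory as $\omega\oplus z$. Let $\tilde\omega$ be $\omega$ with the position and sign of the bead resampled at time $s$. By \eqref{eq:Mecke} and Jensen's inequality, we have to bound the integral of
\[
|f(\omega\oplus z)-f(\tilde\omega\oplus z)|^2 .
\]
The pairs $(\omega,z)$ and $(\tilde\omega,z)$ have the same distribution and the same ranks.

Let $z'$ be a uniformly chosen clear passage through $\cQ_l$, with the time and speed of $z$. Its density is at most $K$. Passing through $h$, we may replace $z$ by $z'$ in both terms at the cost $Cb_j+K\cE$. In $\omega\oplus z'$ the hit at time $s$ is absent, so two gaps have merged into a gap $G'$ of rank at most $j$. The trajectories $\omega\oplus z'$ and $\tilde\omega\oplus z'$ have the same $\Pi_{G'}f$. By \eqref{eq:Mecke}, the remaining integral is at most $K(a_j+\cE)$.
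\end{proof}

\subsection{Proof of \eqref{eq:goal}}
First let $i$ be the bead of the cell $m$, if there is one. Outside a negligible event, the time $t_*/2$ lies in a gap $G$ of rank at most $j_0$. Since $\omega$ and $F_i\omega$ have the same $\Pi_Gf$, the bead contributes at most $4a_{j_0}+\cE$.

For a state $y$ in the cell $m$, let $\omega\oplus y$ be obtained by adding it at time $t_*/2$. The state $y$ and its reversal have the same speed. By Mecke's formula, it therefore suffices to prove
\begin{equation}
\label{eq:last}
\E^0\int|f(\omega\oplus y)-h(\omega,v(y))|^2\,\nu(dy)\le K\tau^{-5}\cE .
\end{equation}
Follow the billiard orbit of $y$ in $\cD_r$ up to its first passage $z$ which is a hit at some loaded disc, a clear passage through a rectangle, or an exit.

We claim that $z$ occurs before time $3t_*/4$, except for a negligible set of $y$. Take a function $0\le\varphi\le1$ on the quotient collision space of $\cD_r$ which equals one outside $\cO_*$, has Lipschitz constant $C/\eps_*$, and has integral at most $1-c\eps_*^\eta$. Apply (B3) with $n=\lceil\log^2T\rceil$ and $k=\lceil\eps_*^{-\eta}\log^2T\rceil$. Outside a negligible set, the orbit in the infinite tube meets a translate of $\cO_*$ within time $Ckn=o(t_*)$. If this happens in a cell with a loaded disc, the passage is clear. Otherwise, by the choice of $\cO$, the particle has left the finite tube after a bounded additional time. This proves the claim.

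We have $\omega\oplus y=\omega\oplus z$. The map $y\mapsto z$ is injective and takes $\nu$ to a restriction of $dz$, and $z$ is within distance $R/4$ of $m$. The clear passages contribute at most $K\cE$ to \eqref{eq:last}, by Lemma \ref{lem:clear}. The hits contribute at most $K\tau^{-5}\cE$, by the bound on $b_{j_0}$ summed over the discs. If there are exits, an end of the tube is within distance $R/4$ of $m$. They then contribute at most $K\cE$, by Lemma \ref{lem:rho}(b), \eqref{eq:trace} and Lemma \ref{lem:exit}.

This proves \eqref{eq:last} and \eqref{eq:goal}, and completes the proof of Proposition \ref{prop:odd}. \qed

\appendix

\section{Proof of Lemma \ref{lem:horse}}
\label{AppHorse}

We follow Katok's construction \cite{Ka80}, treating the flights through the points $o_m$ as additional singularities. Let $\Sigma\subset\cM$ consist of the points whose incoming or outgoing flight is tangent to a scatterer or contains some $o_m$. In each cell this is a finite union of compact smooth curves. Let $\Lambda>1$ be the hyperbolicity constant of $\cF$.

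By the Borel--Cantelli lemma and Lusin's theorem, there are $\delta>0$ and a compact set $\cP$ of positive area in the zeroth cell on which the stable and unstable directions are continuous and
\[
\dist(\cF^jz,\Sigma)\ge\delta\Lambda^{-|j|/100}\quad\text{for all }j\in\mathbb Z .
\]
Let $\cQ$ be a small rhombus centered at a density point of $\cP$, with sides along these directions. Let $\cP'$ be the part of $\cP$ in the concentric rhombus ten times smaller. Since $\cF$ is conservative, the areas of the sets $\cP'\cap\cF^{-n}\cP'$ have an infinite sum. So they exceed $n^{-2}$ for arbitrarily large $n$.

Take such an $n$ and a point $z\in\cP'\cap\cF^{-n}\cP'$. The graph transform along its orbit gives a strip through $z$ which crosses $\cQ$ in the stable direction, and which $\cF^n$ maps onto a strip crossing $\cQ$ in the unstable direction. Its $j$th image has diameter at most $C\operatorname{diam}(\cQ)\Lambda^{-\min(j,n-j)}$. This is much less than $\dist(\cF^jz,\Sigma)$, so $\Sigma$ is never met. The first two derivatives of $\cF^{\pm1}$ are $O(\dist(\cdot,\Sigma)^{-10})$. Hence the distortion on the strip is bounded uniformly in $n$.

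Different strips are disjoint. Choose finitely many which cover half of $\cP'\cap\cF^{-n}\cP'$. Their widths satisfy $a_i\le C\Lambda^{-n}$ and $\sum a_i\ge cn^{-2}$. Thus $\sum a_i^{1-\eta}\ge cn^{-2}\Lambda^{\eta n}$, which tends to infinity.

The strips define a horseshoe for the $C^2$ map $\cF^n$. Let $\cX,\cY$ be its stable and unstable leaves in $\cQ$. Property (a) holds because there are finitely many closed strips, and each returns to the zeroth cell. By Bowen's formula the transversal dimension $d$ exceeds $1-\eta$ when $n$ is large. It is the same for both families, since area is preserved. The holonomies of a $C^2$ surface horseshoe are $C^1$, and the $d$-dimensional Hausdorff measures on its transversals have the property stated in (b), see \cite[Chapter 4 and Appendix 1]{PT93}.

To prove (c), use (B2) to find an arc whose image crosses a leaf of $\cX$. This image also crosses uncountably many nearby leaves. Only countably many points of the arc meet $\Sigma$ on the way, because the relevant curves are transversal to unstable curves. Take a small arc about one of the other crossing points. The argument for the other families is the same. \qed

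\section{Two auxiliary facts}
\label{AppAux}

\subsection{Sums of shifts}

\begin{lemma}
\label{lem:sum}
Let $S\subset[-a,a]$ be a compact symmetric set of measure at least $1/N$, where $a,N\ge1$. Every $s\in[-1,1]$ is a sum of at most $C(a)N^2$ elements of $S$, with all partial sums in $[-a-1,a+1]$.
\end{lemma}

\begin{proof}
Choose $\ell\in S$ with $\ell\ge1/(2N)$. The image of $S$ in $\mathbb R/\ell\mathbb Z$ has normalized measure at least $1/(3aN)$. By the Raikov--Kneser inequality \cite{Kn56}, its $n$-fold sumset is the whole circle for $n=\lceil3aN\rceil$. So $s$ is a sum of $n$ elements of $S$ and at most $(na+1)/\ell$ copies of $\pm\ell$. To order the terms, take a positive one whenever the partial sum is below $s$, and a negative one whenever it is above.
\end{proof}

\subsection{Linear response}
We verify the last statement of Section \ref{SSCurrent}. Let $Y=\sum(1-\chi(q)/L)\,\alpha(v)$, summed over the free and bound particles. The local equilibrium mentioned there has density proportional to $e^{\delta Y}$. Let $I_t$ and $O_t$ be the charges injected and absorbed at the left end up to time $t$. The perturbed process on $[0,t]$ has density proportional to $e^{\delta(Y(X_0)+I_t)}$. Conservation of charge gives
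\[
Y(X_0)+I_t=Y(X_t)+O_t+\frac1L\int_0^tJ(X_s)\,ds .
\]
In equilibrium $Y(X_t)$ is even and $J(X_t)$ is odd. Also $O_t$ is a function of the outgoing lead at time $t$, so it is independent of $X_t$. Therefore
\[
\partial_\delta\E\Big[\frac{J(X_t)}L\Big]_{\delta=0}=\frac1{L^2}\int_0^t\E[J(X_0)J(X_s)]\,ds .
\]
Integrating against $\lambda e^{-\lambda t}dt$ gives $\kappa_L(\lambda)/L$.

\end{document}
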